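\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}{Fact}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\TL}{\mathbb T_L}
\newcommand{\G}{\mathcal G}
\newcommand{\ep}{\varepsilon}
\newcommand{\so}{\sigma^{(1)}}
\newcommand{\st}{\sigma^{(2)}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Absence of magnetization at criticality\\ for the spin $O(N)$ model, for every $N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $N\ge2$ and $d\ge3$, we show that the spontaneous magnetization of the nearest-neighbour spin $O(N)$ model on $\Z^d$ is continuous in the temperature, and hence vanishes at the critical point. We also show that, in every dimension and at every temperature, the ergodic Gibbs measures are the rotations of a single measure. In particular there is no latent heat. The main new ingredient is that the Lee--Yang property survives, up to a negligible error, a weak antiferromagnetic perturbation of arbitrary finite range.
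\end{abstract}

\section{Introduction}

Does order appear gradually at a critical point, or with a jump? For Bernoulli percolation, Duminil-Copin, Sidoravicius and Tassion \cite{DST} excluded a jump on slabs, and discussed the same question on $\Z^d$ and for dependent models. Several of those cases are now settled. Percolation on $\Z^d$ was treated in 2026 through the inequality conjectured by Kozma and Nitzan \cite{KN} (see \cite{Gou} for an account), and Wu and Yang \cite{WY} treated the random-cluster model with $1<q<2$. The Ising model had been handled earlier by Aizenman, Duminil-Copin and Sidoravicius \cite{ADS}. These proofs use percolation representations with strong monotonicity properties. For spins with a continuous symmetry, a transition has been known to occur in dimension $d\ge3$ since the work of Fr\"ohlich, Simon and Spencer \cite{FSS}, but its continuity is listed as open in \cite{DL} even for the XY model.

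We prove continuity with no restriction on the number of spin components.
\medbreak
Let $\TL=(\Z/L\Z)^d$. Attach to each $u\in\TL$ a unit vector $\sigma_u=(\so_u,\dots,\sigma^{(N)}_u)\in\R^N$, and write $d\sigma$ for the product of the uniform probability measures. The \emph{spin $O(N)$ model} at inverse temperature $\beta$ and field $h$ is the probability measure $\av{\cdot}_{L,h}$ proportional to
\[
\exp\Big(\beta\sum_{\{u,v\}\text{ edge}}\sigma_u\cdot\sigma_v+h\sum_u\so_u\Big)\,d\sigma .
\]
Let $Z_L(h)$ be its normalizing constant. The pressure $f(\beta,h)=\lim L^{-d}\log Z_L(h)$ is convex, and even in $h$. The spontaneous magnetization and the critical point are
\[
m^*(\beta)=\lim_{h\downarrow0}\frac{f(\beta,h)-f(\beta,0)}h,\qquad \beta_c=\inf\{\beta:m^*(\beta)>0\}.
\]
For $d\ge3$ one has $0<\beta_c<\infty$.

\begin{theorem}\label{thm:cont}
For any $N\ge2$ and $d\ge3$, the function $m^*$ is continuous on $[0,\infty)$. In particular, $m^*(\beta_c)=0$.
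\end{theorem}

The difficulty for general $N$ is the lack of monotonicity. Ginibre's inequality \cite{Gin} concerns $N=2$, and the inequalities of \cite{Dun,KPV} between groups of components stop at $N=4$. We use none of them. Symmetry and reflection positivity alone cannot suffice, since they are shared by the nonlinear $O(N)$ models of van Enter and Shlosman \cite{vES}, which have a first-order transition.

\paragraph{Gibbs measures.} Let $\G_\beta$ be the set of translation-invariant Gibbs measures on $\Z^d$ at zero field. Let $\mu^+$ be a limit of $\av{\cdot}_{L,h}$ as $L\to\infty$ and then $h\downarrow0$, along subsequences.

\begin{theorem}\label{thm:gibbs}
For any $N\ge2$, $d\ge1$ and $\beta>0$, the ergodic elements of $\G_\beta$ are exactly the rotations of $\mu^+$. If $m^*(\beta)=0$, then $\G_\beta=\{\mu^+\}$. The function $\beta\mapsto f(\beta,0)$ is continuously differentiable on $(0,\infty)$.
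\end{theorem}

Together, the two theorems show that there is only one translation-invariant Gibbs measure at $\beta_c$. The Ising analogue of Theorem~\ref{thm:gibbs} is due to Bodineau \cite{Bod} and Raoufi \cite{Rao}. For $N=2$, the classical results cover the values of $\beta$ where $m^*$ vanishes \cite{BFL} or where the pressure is differentiable \cite{MMP}. For general $N$, Garban and de Montgolfier \cite[Remark~4]{GM} describe the problem as out of reach without Griffiths' second inequality.

\paragraph{The role of the Lee--Yang theorem.} Our substitute for monotonicity is the location of the zeros of the partition function in the complex field. The theorem of Lee and Yang \cite{LY} was extended to $N=2,3$ in the 1970s (see \cite{SF,DN,LS}), and very recently to all $N$ in \cite{LY1,LY2}. We need a version for single-site functions that are not assumed to be Laplace transforms of positive measures. We therefore include a proof (Lemma~\ref{lem:LY}), without claiming priority for it.

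Analyticity in $h>0$ does not by itself prevent $m^*$ from jumping. The new step is to retain this analyticity after adding an interaction of the \emph{wrong sign}, which penalizes magnetized states (Lemma~\ref{lem:AF}).

\paragraph{What is not proved here?} We obtain no rate for the vanishing of $m^*$. We do not show that correlations decay exponentially for all $\beta<\beta_c$, nor that $m^*$ is monotone. Theorem~\ref{thm:cont} does apply at every boundary point of $\{m^*>0\}$.

\paragraph{Notation.} For a finite $B\subset\Z^d$, put $M_B=|B|^{-1}\sum_{u\in B}\sigma_u$, and write $M_R$ when $B=\{1,\dots,R\}^d$. We use the following standard facts (see \cite{Geo}).
\begin{itemize}
\item[(a)] The ergodic components $\nu$ of $\mu\in\G_\beta$ belong to $\G_\beta$. The limit $q(\mu)=\lim_R\mu(|M_R|^2)$ is the average of $|\nu(\sigma_0)|^2$. It is also the mass at $0$ of the spectral measure of $u\mapsto\mu(\sigma_0\cdot\sigma_u)$, so $q(\mu)\le\mu(|M_R|^2)$ for all $R$.
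\item[(b)] By Jensen's inequality, adding a periodic finite-range term to the exponent increases the pressure by at least the $\mu$-mean of this term per site, for any $\mu\in\G_\beta$. In particular $|\mu(\sigma_0)|\le m^*$ and $q(\mu)\le (m^*)^2$.
\item[(c)] $\mu^+\in\G_\beta$ and $\mu^+(\sigma_0)=m^*e_1$.
\end{itemize}
The dot product is extended bilinearly to $\C^N$.

\section{Proof}

\paragraph{Outline of the proof.} There are four steps.
\begin{itemize}
\item We penalize the squared magnetization of large boxes with a small strength $\tau$, and apply a field $s\tau$. To first order in $\tau$, the pressure is affine in $s$ for large $s$. If it is also analytic in $s$, then it is affine down to $s=0$. This forces every ergodic Gibbs measure to have magnetization of norm $m^*$.
\item The infrared bound converts this statement into Theorem~\ref{thm:cont}.
\item We prove the analyticity. Up to an error smaller than any power of $\ep$, a spin can be written as a Lee--Yang spin plus a Gaussian vector of variance $\ep$. Integrating out the Gaussian parts creates ferromagnetic couplings between all the sites of a box, and these absorb the penalty.
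\item Finally, we deduce Theorem~\ref{thm:gibbs} by inserting sparse local modifications of the couplings.
\end{itemize}

\subsection{The magnetization of Gibbs measures}

Call $\ell:[0,\infty)\to\R$ a \emph{Lee--Yang function} if $w\mapsto\ell(\sqrt w)-\ell(0)$ is a Bernstein function, that is, if it is nonnegative and has a completely monotone derivative on $(0,\infty)$. Constants, $h^2$ and $\log(1+h^2/a)$ with $a>0$ are examples. This class is a convex cone, it is closed under dilations of the variable and under pointwise limits, and its members are real-analytic on $(0,\infty)$; see \cite[Chapter~3]{SSV}.

Fix $\beta>0$ and $R\ge1$, and let $L\ge3(R+1)$ be a multiple of $R+1$. The \emph{boxes} are the translates of $\{1,\dots,R\}^d$ by $(R+1)\Z^d$ in $\TL$. No edge joins two different boxes. Put
\[
Z_L(\tau,h)=\int\exp\Big(\beta\sum_{\{u,v\}\text{ edge}}\sigma_u\cdot\sigma_v+h\sum_u\so_u-\tau\sum_{B\text{ box}}|B|\,|M_B|^2\Big)\,d\sigma .
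\]

\begin{lemma}[Antiferromagnetic Lemma]\label{lem:AF}
There are sequences $\tau_K\downarrow0$ and $\delta_K=o(\tau_K)$, depending only on $d,N,\beta,R$, with the following property. For all large $K$ and all $L$ as above, some Lee--Yang function $\ell$ satisfies
\[
|\log Z_L(\tau_K,h)-\ell(h)|\le\delta_KL^d\qquad\text{for all }h\in[0,1].
\]
\end{lemma}

We postpone the proof to Section~\ref{sec:AF} and first draw the consequence.

\begin{proposition}\label{prop:mag}
For any $d\ge1$ and $\mu\in\G_\beta$, we have $q(\mu)=m^*(\beta)^2$. In particular $|\mu(\sigma_0)|=m^*(\beta)$ if $\mu$ is ergodic.
\end{proposition}

\begin{proof}
Write $m=m^*(\beta)$ and $p_R(\tau,h)=\lim_LL^{-d}\log Z_L(\tau,h)$. The convergence is locally uniform. By convexity,
\[
g_R(s)=\lim_{\tau\downarrow0}\frac{p_R(\tau,s\tau)-f(\beta,0)}\tau
\]
exists for $s\ge0$. It is $1$-Lipschitz, and $g_R(0)\in[-1,0]$.

For each $K$, choose $L_K$ such that $L_K^{-d}\log Z_{L_K}(\tau_K,\cdot)$ is within $\tau_K^2$ of $p_R(\tau_K,\cdot)$ on $[0,1]$. If $\ell_K$ is given by Lemma~\ref{lem:AF}, then
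\[
g_R(s)=\lim_{K\to\infty}\tau_K^{-1}\big(L_K^{-d}\ell_K(s\tau_K)-f(\beta,0)\big).
\]
Hence $g_R$ is a Lee--Yang function. So is any subsequential limit $g$ of $g_R$ as $R\to\infty$. Thus $g$ is analytic on $(0,\infty)$, and it is $1$-Lipschitz on $[0,\infty)$.

By (b), every $\mu\in\G_\beta$ gives the lower bound
\begin{equation}\label{eq:lower}
g(s)\ge s\,\mu(\so_0)-q(\mu).
\end{equation}
For an upper bound, use $-|M_B|^2\le m^2-2m\,M_B\cdot e_1$. The boxes cover a fraction $\theta_R=(R/(R+1))^d$ of the sites, so
\[
p_R(\tau,s\tau)\le f\big(\beta,(s-2m)\tau\big)+\tau m^2+2\tau(1-\theta_R).
\]
It follows that $g(s)\le m(s-2m)+m^2=ms-m^2$ for $s\ge2m$. The reverse inequality is \eqref{eq:lower} for $\mu^+$, because $q(\mu^+)\le m^2$.

Therefore $g(s)=ms-m^2$ for $s\ge2m$. Analyticity and continuity extend this to all $s\ge0$. At $s=0$, \eqref{eq:lower} now reads $q(\mu)\ge m^2$, and (b) gives equality.
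\end{proof}

\subsection{The continuity step}

Let $d\ge3$. The function $m^*(\beta)=\inf_{h>0}(f(\beta,h)-f(\beta,0))/h$ is upper semicontinuous, and it vanishes near $\beta=0$. It remains to prove lower semicontinuity at $\beta>0$.

Let $\mu^0_\beta\in\G_\beta$ be a subsequential limit of $\av{\cdot}_{L,0}$ with $L$ even. By the infrared bound \cite{FSS}, its spectral measure consists of an atom at $0$ and a density on $[-\pi,\pi]^d$ bounded by $C/(\beta|k|^2)$, where $C=C(d,N)$. Proposition~\ref{prop:mag} identifies the atom. Since $|k|^{-2}$ is integrable,
\[
\mu^0_\beta(|M_R|^2)\le m^*(\beta)^2+\eta_R/\beta,
\]
where $\eta_R\to0$ does not depend on $\beta$.

Let $\beta_n\to\beta$. Pass to a subsequence along which $m^*(\beta_n)$ tends to its lower limit and $\mu^0_{\beta_n}$ converges to some $\mu$. Then $\mu\in\G_\beta$, and a second use of Proposition~\ref{prop:mag} gives
\[
m^*(\beta)^2=q(\mu)\le\mu(|M_R|^2)\le\liminf_nm^*(\beta_n)^2+\eta_R/\beta .
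\]
Letting $R\to\infty$ proves Theorem~\ref{thm:cont}, given Lemma~\ref{lem:AF}.

\subsection{The proof of Lemma~\ref{lem:AF} (the Antiferromagnetic Lemma)}\label{sec:AF}

Write $x=(z,\xi)\in\C\times\C^{N-1}$ and consider the open convex cone
\[
T=\{(z,\xi):\re z>|\im\xi|\}.
\]
If $x=a+ib\in T$ with $a,b$ real and $a\cdot b=0$, then $|\im z|\le|\re\xi|$, and so $|b|<|a|$. Consequently
\begin{equation}\label{eq:slit}
x\cdot x\notin(-\infty,0]\qquad\text{for }x\in T.
\end{equation}
Let $\Delta$ be the Laplacian in the $N$ complex variables. The one-variable case of the next lemma is classical \cite{deB}.

\begin{lemma}\label{lem:heat}
If a polynomial $P$ on $\C^N$ has no zero in $T$, then neither has $e^{t\Delta}P$, for any $t\ge0$.
\end{lemma}

\begin{proof}
We may assume that $P$ has degree $D\ge2$. Its top homogeneous part $H$ is the limit of $\lambda^{-D}P(\lambda x)$. By Hurwitz's theorem, $H$ has no zero in $T$, and hence none in $-T$. So we may take $P$ monic of degree $D$ in $z$, and for real $\xi$ the roots of $H(\cdot,\xi)$ are purely imaginary. Write $y=\im\xi$ and fix $t_0>0$.

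\emph{Step 1: a perturbation.} For $\delta,\eta>0$ and $\kappa_1\in(0,1)$, let
\[
Q^\circ=\prod_{a=1}^{N-1}(1+i\eta\xi_a\partial_z)^D\,\big[P(z+\delta,\kappa_1\xi)\big].
\]
If a polynomial $r(z)$ of degree $D$ has its roots in $\re z\le c$, then $\re(r/r')\ge(\re z-c)/D$ for $\re z>c$. So the roots of $r+\lambda r'$ lie in $\re z\le c+D|\re\lambda|$. The zeros of $Q^\circ$ therefore satisfy $\re z\le\kappa_0|y|-\delta$, where $\kappa_0=\kappa_1+ND^2\eta$. We take $\eta$ so small that $\kappa_0<1$.

For imaginary $\lambda\ne0$, the operator $1+\lambda\partial_z$ keeps imaginary roots imaginary, lowers each multiplicity by one, and creates only simple roots. Hence the top part of $Q^\circ$ has simple roots in $z$ for every real $\xi\neq0$. This device is due to Nuij \cite{Nui}.

The critical values of the polynomials $e^{t\Delta}Q^\circ$, $0\le t\le t_0$, form a semialgebraic set of real dimension at most one. Choose $w$ outside this set with $|w|<\delta^D$, and put $Q_t=e^{t\Delta}Q^\circ-w$. Each zero set $\{Q_t=0\}$ is smooth. Since $|Q^\circ|\ge\delta^D$ when $\re z\ge\kappa_0|y|$, the zeros of $Q_0$ satisfy $\re z\le\kappa_0|y|$.

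Fix $\kappa\in(\kappa_0,1)$ and set
\[
b(y)=\kappa\sqrt{\delta^2+|y|^2},\qquad\psi(x)=\re z-b(y).
\]
We claim that $\psi\le0$ at every zero of $Q_t$, for $t\le t_0$. Note that $b(y)\ge\kappa_0|y|+c_0$ for some $c_0>0$. In particular the claim holds at $t=0$.

\emph{Step 2: zeros with $|\xi|$ large.} Uniformly in $t\le t_0$, the roots of $Q_t(\cdot,\xi)$ are within $o(|\xi|)$ of those of the top part, which satisfy $\re z\le\kappa_0|y|$. So for any $c>0$ we have $\psi<0$ at the zeros with $|y|\ge c|\xi|$ and $|\xi|$ large.

If $c$ is small and $|y|\le c|\xi|$, the roots are separated by a constant multiple of $|\xi|$, by Step~1. As $Q_t-Q_0$ has degree at most $D-2$, Rouch\'e's theorem places each root of $Q_t(\cdot,\xi)$ within $O(1/|\xi|)$ of a root of $Q_0(\cdot,\xi)$. Again $\psi<0$ for large $|\xi|$.

\emph{Step 3: a maximum principle.} Suppose that the claim fails. For small $\gamma>0$, the function $\psi(x)-\gamma t$ then attains a positive maximum on $\{(t,x):0\le t\le t_0,\ Q_t(x)=0\}$, at a point with $t>0$. At this point, the complex tangent hyperplane to the zero set is contained in the kernel of $d\psi$. Hence $\partial_zQ_t\ne0$, and locally
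\[
Q_t=U\cdot(z-g(t,\xi)),\qquad U\ne0.
\]
Let $p=\nabla b(y)$, a real vector with $|p|\le\kappa$, and let $B=\nabla^2_\xi g$. Maximality gives
\begin{equation}\label{eq:max}
\re\partial_tg\ge\gamma,\qquad\nabla_\xi g=-ip,\qquad\re(a^{\mathsf T}Ba)\le0\quad\text{for }a\in\R^{N-1}.
\end{equation}
Put $n=(1,ip)$. The heat equation at our point reads $\partial_tg=\operatorname{tr}B-2\partial_nU/U$. The polynomial $r(\zeta)=Q_t(x+\zeta n)$ has the expansion
\[
r(\zeta)=U(x+\zeta n)\Big[(1-|p|^2)\zeta+\tfrac12\,p^{\mathsf T}Bp\,\zeta^2+O(\zeta^3)\Big].
\]
Let $\zeta_j$ be its nonzero roots, so that $r''(0)/r'(0)=-2\sum_j\zeta_j^{-1}$. Eliminating $\partial_nU/U$ yields
\[
\partial_tg=\operatorname{tr}B+\frac{p^{\mathsf T}Bp}{1-|p|^2}+2\sum_j\frac1{\zeta_j}.
\]
If $\re\zeta>0$, then $\psi(x+\zeta n)-\psi(x)\ge(1-\kappa^2)\re\zeta>0$. Maximality thus forces $\re\zeta_j\le0$ for all $j$. All three terms on the right have nonpositive real part, which contradicts \eqref{eq:max}.

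The zeros of $Q_t$ therefore satisfy $\re z\le|y|+\delta$. Let $w,\eta,\delta\to0$ and $\kappa_1\to1$. Then $Q_t\to e^{t\Delta}P$, and the lemma follows from the continuity of the roots of monic polynomials.
\end{proof}

A \emph{Laguerre function} is a function on $\C^N$ of the form $\Phi(x)=\prod_k(1+x\cdot x/a_k)$, with $a_k>0$ and $\sum_k1/a_k<\infty$. It is $O(e^{\gamma|x|^2})$ for every $\gamma>0$, and so are its partial products, uniformly. The main example is
\[
F(x)=\int e^{x\cdot\sigma}\,d\sigma=\prod_{k\ge1}\Big(1+\frac{x\cdot x}{j_k^2}\Big),
\]
where $j_1<j_2<\cdots$ are the positive zeros of the Bessel function of order $N/2-1$.

Let $V$ be a finite set. Call a symmetric matrix $J$ on $V$ \emph{dominant} if its entries are nonnegative and $J_{uu}\ge\sum_{v\ne u}J_{uv}$ for all $u$. For $J$ positive semidefinite, let $\Gamma^J\in(\R^N)^V$ be a centred Gaussian vector with covariance $J\otimes I_N$. Then
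\begin{equation}\label{eq:HS}
\int\exp\Big(\tfrac12\sum_{u,v}J_{uv}\,\sigma_u\cdot\sigma_v+\sum_ux_u\cdot\sigma_u\Big)\,d\sigma=\E\prod_uF(x_u+\Gamma^J_u).
\end{equation}
On the left, the diagonal of $J$ only contributes a constant factor. So every finite ferromagnetic $O(N)$ model is of this form with $J$ dominant.

\begin{lemma}\label{lem:LY}
Let $J$ be dominant and let $\Phi_u$, $u\in V$, be Laguerre functions. Then $x\mapsto\E\prod_u\Phi_u(x_u+\Gamma^J_u)$ is a locally uniform limit of even polynomials that are positive for real $x$ and have no zero in $T^V$.
\end{lemma}

\begin{proof}
By dominated convergence, it suffices to treat finite products $\Phi_u$. Evenness and positivity are then clear. By \eqref{eq:slit}, $\prod_u\Phi_u(x_u)$ has no zero in $T^V$.

A dominant matrix is a finite sum of matrices $aa^{\mathsf T}$ with $a\in[0,\infty)^V$. So it is enough to check that the operation $P\mapsto\E P\big((x_u+a_uG)_u\big)$, with $G$ standard Gaussian in $\R^N$, preserves the absence of zeros in $T^V$. Given $x\in T^V$, choose $\delta>0$ with $x_u-\delta a_ue_1\in T$ for all $u$. The polynomial $Q(x')=P\big((x_u-\delta a_ue_1+a_ux')_u\big)$ has no zero in $T$. By Lemma~\ref{lem:heat}, $\E Q(\delta e_1+G)=(e^{\Delta/2}Q)(\delta e_1)\ne0$.
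\end{proof}

The function $F$ has no Gaussian factor. The next lemma produces one at very little cost, by moving finitely many zeros.

\begin{lemma}\label{lem:gauss}
There are $\ep_K\downarrow0$ and Laguerre functions $\Phi_K$ such that $F_K(x)=\Phi_K(x)e^{\ep_Kx\cdot x/2}$ satisfies, for every $\gamma>0$ and every $n\geq1$,
\[
\sup_{x\in\R^N}e^{-\gamma|x|^2}\,|F_K(x)-F(x)|=o(\ep_K^n)\qquad\text{as }K\to\infty.
\]
\end{lemma}

\begin{proof}
Write $F(x)=\varphi(x\cdot x)$, so that $\varphi(w)\le e^{\sqrt w}$ for $w\ge0$. Let $P(w)=\prod_{k\le K}(1+w/j_k^2)$, and let $\tilde P$ be the Taylor polynomial of degree $K$ of $P(w)e^{-\ep w/2}$.

We first locate the roots of $\tilde P$. The Bessel zeros satisfy $j_k\le Ck$ and $j_{k+1}-j_k\ge c$. Put $r_0=0$ and $r_i=(j_i+j_{i+1})/2$ for $1\le i\le K$. Then $P(-r_i^2)$ has sign $(-1)^i$, and
\[
|P(-r_i^2)|\ge\prod_{k\le K}\frac{|j_k-r_i|}{j_k}\ge c_1^K\,\frac{i!\,(K-i)!}{K!}\ge(c_1/2)^K .
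\]
Comparing coefficients, for $|w|\le r_K^2$ we have
\[
|\tilde P(w)-P(w)|\le P(r_K^2)\big(e^{\ep r_K^2/2}-1\big)\le e^{r_K}\big(e^{\ep r_K^2/2}-1\big).
\]
Take $\ep=\ep_K=e^{-C_2K}$ with $C_2$ large. Then $\tilde P$ has the same sign as $P$ at the $K+1$ points $-r_i^2$, so it has $K$ negative roots. Hence $\Phi_K(x)=(\tilde P\varphi/P)(x\cdot x)$ is a Laguerre function.

Now let $w=|x|^2\ge0$. The series of $\tilde P-Pe^{-\ep w/2}$ only has terms of degree larger than $K$. Therefore
\[
|\tilde P(w)-P(w)e^{-\ep w/2}|\le K^{-K}P(Kw)e^{\ep Kw/2}\le K^{-K}e^{\sqrt{Kw}+\ep Kw/2}.
\]
Multiplying by $(\varphi/P)(w)e^{\ep w/2}\le e^{\sqrt w+\ep w/2}$ gives $|F_K(x)-F(x)|\le K^{-K}e^{C_\gamma K}e^{\gamma w}$ for large $K$. Finally, $K^{-K}e^{C_\gamma K}=o(e^{-nC_2K})$ for every $n$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:AF}]
Constants below may depend on $d,N,\beta,R$, but not on $L$ or $K$. Set
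\[
\ep=\ep_K,\qquad\tau=\tau_K=\ep_K^{\,dR+1}.
\]
Let $A$ be the union of the boxes and $\mathrm{Adj}$ the adjacency matrix of $\TL$. Let $\Pi_{uv}=R^{-d}$ if $u,v$ lie in the same box, and $\Pi_{uv}=0$ otherwise. For large $K$, the matrix
\[
J=(2d\beta+1)I+\beta\,\mathrm{Adj}-2\tau\Pi
\]
is positive definite. By \eqref{eq:HS}, $Z_L(\tau,h)$ equals $Z(h)=\E\prod_uF(he_1+\Gamma^J_u)$, up to a factor that does not depend on $h$. We compare it with
\[
\tilde Z(h)=\E\Big[\prod_{u\in A}F_K(he_1+\Gamma^J_u)\prod_{u\notin A}F(he_1+\Gamma^J_u)\Big].
\]

\emph{The two functions are close.} For $u\notin A$, write $F$ as an integral over $\sigma_u$, and set $\sigma=0$ on $A$. A Gaussian shift gives
\[
\tilde Z(h)=\int\exp\Big(\tfrac12\sum_{u,v}J_{uv}\sigma_u\cdot\sigma_v+h\sum_u\so_u\Big)\prod_B\tilde\zeta_B\prod_{u\notin A}d\sigma_u,
\]
where $\tilde\zeta_B=\E\prod_{u\in B}F_K\big(he_1+(J\sigma)_u+\Gamma^J_u\big)$. We used that the restrictions of $\Gamma^J$ to different boxes are independent. The same formula holds for $Z(h)$, with factors $\zeta_B\ge1$ defined using $F$.

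For $h\in[0,1]$, the shifts $he_1+(J\sigma)_u$ are bounded. Lemma~\ref{lem:gauss}, with $\gamma$ small enough for integrability and $n=dR+1$, gives $|\tilde\zeta_B-\zeta_B|=o(\tau)$ uniformly. Hence
\begin{equation}\label{eq:close}
|\log\tilde Z(h)-\log Z(h)|\le o(\tau)L^d\qquad\text{for }h\in[0,1].
\end{equation}

\emph{The function $\log\tilde Z$ is Lee--Yang.} Let $D$ be the diagonal matrix with entries $\ep\mathbf 1_{u\in A}$, and put
\[
J'=(J^{-1}-D)^{-1}=\sum_{k\ge0}J(DJ)^k,\qquad a=(I-JD)^{-1}\mathbf 1 .
\]
For large $K$ the series converges and all entries of $a$ are positive. Absorbing the Gaussian factors of $F_K$ into the law of $\Gamma^J$ and completing the square, we find
\begin{equation}\label{eq:square}
\tilde Z(h)=c_L\,e^{h^2\mathbf 1^{\mathsf T}Da/2}\;\E\Big[\prod_{u\in A}\Phi_K(a_uhe_1+\Gamma^{J'}_u)\prod_{u\notin A}F(a_uhe_1+\Gamma^{J'}_u)\Big],
\end{equation}
with $c_L>0$ independent of $h$.

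We check that $J'$ is dominant, although $J$ need not be. The $k$th term of $J'_{uv}$ is $\ep^k\sum J_{uw_1}J_{w_1w_2}\cdots J_{w_kv}$, summed over $w_1,\dots,w_k\in A$. In a nonzero product all the $w_i$ lie in one box $B$, and $u,v$ lie in the set $B^+$ formed by $B$ and its neighbours. If $u\ne v$ do not lie in a common $B^+$, then $J'_{uv}=J_{uv}\ge0$.

If they do, some lattice path joins them with at most $dR$ interior vertices, all in $B$. Were $\tau$ equal to zero, all terms would be nonnegative, and this path would give $J'_{uv}\ge c\,\ep^{dR}$. The derivative of $J'$ in $\tau$ is bounded, so in fact
\[
J'_{uv}\ge c\,\ep^{dR}-C\tau>0
\]
for large $K$. Lastly, the rows of $J'-(2d\beta+1)I-\beta\,\mathrm{Adj}$ have $\ell^1$ norm $O(\ep)$. So $J'$ is dominant.

By Lemma~\ref{lem:LY}, the expectation in \eqref{eq:square} is a limit of even polynomials in $h$ that are positive on $\R$ and have no zero in $\re h>0$. Each of them has the form $c\prod_j(1+h^2/b_j)$ with $c,b_j>0$. Thus $\log\tilde Z$ is a Lee--Yang function, and \eqref{eq:close} proves the lemma.
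\end{proof}

\subsection{The proof of Theorem~\ref{thm:gibbs}}

We begin by bounding all covariances by the transverse two-point function. For the longitudinal two-point function with $N=2,3$, a bound of this type goes back to Dunlop and Newman \cite{DN}.

\begin{lemma}\label{lem:cov}
Consider an $O(N)$ model on a finite set, with $N\ge2$, nonnegative couplings, and real fields parallel to $e_1$. Let $U,U'$ be disjoint sets of at most $k$ sites. Let $X,X'$ be monomials of degree at most $k$ in the spin components on $U$ and $U'$ respectively. Then
\[
|\av{XX'}-\av X\av{X'}|\le C(k,N)\sum_{u\in U,\,v\in U'}\av{\st_u\st_v}.
\]
\end{lemma}

\begin{proof}
For $s\in(\C^N)^{U\cup U'}$, put
\[
\phi(s)=\Big\langle\exp\sum_{u\in U\cup U'}\Big(-is^{(2)}_u\st_u+\sum_{\alpha\ne2}s_u^{(\alpha)}\sigma_u^{(\alpha)}\Big)\Big\rangle .
\]
The symmetry $\st\mapsto-\st$ shows that $\phi$ is real for real $s$. Let $\mathcal C$ be the cone of $n\in\R^N$ with $n^{(2)}>|(n^{(\alpha)})_{\alpha\ne2}|$. Apply Lemma~\ref{lem:LY} with $e_2$ in the role of $e_1$. Real fields along $e_1$ are translations that preserve the rotated cone $T$. So $\phi$ is a limit of polynomials that do not vanish when all $\im s_u$ lie in $\mathcal C$.

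Take $n\in\mathcal C^U$ and $n'\in\mathcal C^{U'}$ of norm at most one, and let $\Lambda(\zeta,\zeta')=\log\phi(\zeta n+\zeta'n')$. The spins are bounded, so $\Lambda$ is analytic for $|\zeta|,|\zeta'|<4r$, with $r=r(k)>0$. The property just obtained implies that $\im\partial_\zeta\Lambda\le0$ and $\im\partial_{\zeta'}\Lambda\le0$ whenever $\im\zeta,\im\zeta'\ge0$.

We use an elementary inequality of Rogosinski. If $\sum_ja_jw^j$ has real coefficients and nonnegative imaginary part on the upper half of the disc $|w|<\rho$, then $|a_j|\le j\,a_1\rho^{1-j}$ for $j\ge1$. (Integrate the imaginary part against $\sin j\theta$, and use $|\sin j\theta|\le j\sin\theta$.)

Let $H=-\partial_\zeta\partial_{\zeta'}\Lambda$. Applying the inequality to $-\partial_\zeta\Lambda(\zeta,\cdot)$ with $\zeta$ real gives $H(\zeta,0)\ge0$ and $|H(\zeta,\zeta')|\le CH(\zeta,0)$ for $|\zeta'|\le2r$. The symmetric statement also holds. Hence
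\[
|H(\zeta,\zeta')|\le C^2H(0,0)\quad\text{if }|\zeta|,|\zeta'|\le2r\text{ and one of }\zeta,\zeta'\text{ is real.}
\]
Following Bernstein, expand $H$ in Chebyshev polynomials on $[-r,r]^2$. Analyticity in each variable separately bounds the coefficient of index $(j,l)$ by $C'H(0,0)\min(3^{-j},3^{-l})$. So each derivative of $H$ at the origin is at most a constant times $H(0,0)$.

The quantity $H(0,0)$ is bilinear in $(n,n')$ and nonnegative on the cones. It therefore does not decrease if we replace every $n_u$ and $n'_v$ by $2e_2$. This gives $H(0,0)\le4\sum_{u\in U,v\in U'}\av{\st_u\st_v}$. As $(n,n')$ ranges over an open set, polarization yields the required bound for every joint cumulant of order at most $2k$ that involves both $U$ and $U'$. The covariance of $X$ and $X'$ is a sum of products of bounded cumulants, and each product contains one such factor.
\end{proof}

Let $J^\beta_{uv}=\beta\mathbf 1_{\{u,v\}\text{ edge}}$, and add to $\Z^d$ an extra isolated site $*$. A \emph{modification} is a family $J$ of nonnegative couplings on the pairs of $\Z^d\cup\{*\}$ that differs from $J^\beta$ on finitely many pairs. Its weight is the local function
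\[
W_J=\int\exp\Big(\sum_{\{u,v\}}(J_{uv}-J^\beta_{uv})\,\sigma_u\cdot\sigma_v\Big)\,d\sigma_* .
\]
\emph{For the next two facts, fix $\mu\in\G_\beta$ with $\mu(\sigma_0)=m^*e_1$.}

\begin{fact}\label{fact:1}
For every modification $J$, we have $\mu(W_J)\le\mu^+(W_J)$.
\end{fact}

\begin{proof}[Proof of Fact~\ref{fact:1}]
Write $W=W_J$. Let $U$ be a cube containing the lattice sites of all modified pairs, and let $\Lambda\supset U$ be a larger cube. Identify $\TL$ with a cube $Q_L\subset\Z^d$. Choose a set $I$ of at least $c(\Lambda)L^d$ vectors $z$ such that the cubes $\Lambda+z$ lie in $Q_L$, at distance at least $2$ from each other and from $Q_L^c$.

Give each $z\in I$ its own extra site, with no field. Let $U_z$ be $U+z$ together with this site, and let $W_z$ be the translate of $W$. For $A\subset I$, let $Z_A$ and $\av{\cdot}_A$ refer to the torus model with field $h>0$ and with the modification inserted at each $z\in A$. Fix $I_0\subset I$, and let $A$ contain each point of $I_0$ independently with probability $\ep$. We estimate $\mathcal F(\ep)=\E\log Z_A$ in two ways.

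\emph{Upper bound.} We have $\mathcal F'(0)=|I_0|\,c_{L,h}$, where $c_{L,h}=\log\av W_{L,h}$. The derivative $\mathcal F''(\ep)$ is the sum over $z\ne z'$ in $I_0$ of the expected second difference of $\log Z_A$ at $z$ and $z'$. Interpolate the couplings at $z$ and $z'$ linearly; they remain nonnegative. By Lemma~\ref{lem:cov}, the second difference is at most
\[
C\sup\sum_{u\in U_z,\,v\in U_{z'}}\av{\st_u\st_v}',
\]
where the supremum is over the interpolating measures $\av{\cdot}'$. Each term equals $\av{YY'}_A$ for uniformly bounded functions $Y,Y'$ of the spins in $U_z,U_{z'}$ respectively, both odd under $\st\mapsto-\st$.

Under $\av{\cdot}_A$, condition on everything except the signs of $\st$, as in \cite{Wol}. These signs form a zero-field Ising ferromagnet, and we use its Edwards--Sokal coupling. In particular
\[
\av{\st_a\st_b}_A=\big\langle|\st_a\st_b|\,\mathbf 1_{a\leftrightarrow b}\big\rangle_A\ge0 .
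\]
Flipping the clusters that meet $U_z$ shows that $|\av{YY'}_A|$ is at most a constant times the probability that $U_z\leftrightarrow U_{z'}$.

A shortest such connection starts with an unmodified edge from $U_z$ to a site $a$, and ends with a different unmodified edge from a site $b$ to $U_{z'}$. Given the other edges, these two are open with probability at most $4\beta^2|\st_a\st_b|$. So the connection probability is at most $4\beta^2\sum\av{\st_a\st_b}_A$, summed over the choices of the two edges.

Rotating all spins in the plane of $e_1,e_2$ gives the Ward identity
\[
h\sum_{b\in\TL}\av{\st_a\st_b}_A=\av{\so_a}_A\le1 .
\]
Summing over $z'$ and then over $z$, we obtain $|\mathcal F''|\le C|I|/h$. Thus
\begin{equation}\label{eq:up}
\mathcal F(\ep)\le\log Z_L(h)+\ep|I_0|\,c_{L,h}+C\ep^2|I|/h .
\end{equation}

\emph{Lower bound.} Let $\av{\cdot}^\omega$ be the zero-field Gibbs measure in $Q_L$ with boundary condition $\omega$. Changing boundary conditions has a surface cost, so
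\[
\log Z_A\ge\log Z_L(0)+\log\Big\langle e^{h\sum_u\so_u}\prod_{z\in A}W_z\Big\rangle^\omega-CL^{d-1}.
\]
Let $V_z$ be the logarithm of the zero-field conditional expectation of $W_z$ given the spins outside $\Lambda+z$. Remove the field in the cubes $\Lambda+z$, $z\in A$, integrate out their spins, and apply Jensen's inequality. After averaging over $A$, we get
\begin{equation}\label{eq:down}
\mathcal F(\ep)\ge\log Z_L(0)+h\sum_{u\in Q_L}\av{\so_u}^\omega+\ep\sum_{z\in I_0}\av{V_z}^\omega-2h\ep|\Lambda||I|-CL^{d-1}.
\end{equation}

\emph{Conclusion.} Both bounds hold for every $I_0$ and $\omega$. Choose $I_0=\{z:\av{V_z}^\omega>c_{L,h}\}$, and average over $\omega$ with law $\mu$. Let $\mathcal T$ be the tail $\sigma$-field. Conditional Jensen and translation invariance turn \eqref{eq:up} and \eqref{eq:down} into
\[
\mu\Big[\big(\mu(V_0|\mathcal T)-c_{L,h}\big)_+\Big]\le\frac{\log Z_L(h)-\log Z_L(0)-hm^*L^d+CL^{d-1}}{\ep|I|}+2h|\Lambda|+\frac{C\ep}h .
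\]
Take $\ep=\delta h$. Let $L\to\infty$ and then $h\downarrow0$, along the subsequences defining $\mu^+$. The first term on the right tends to zero, because $f(\beta,h)-f(\beta,0)-hm^*=o(h)$. Letting $\delta\downarrow0$ gives $\mu(V_0|\mathcal T)\le\log\mu^+(W)$ almost surely.

As $\Lambda\uparrow\Z^d$, the backward martingale theorem shows that $V_0\to\log\mu(W|\mathcal T)$ in $L^1$. Hence $\mu(W|\mathcal T)\le\mu^+(W)$ almost surely, and the fact follows.
\end{proof}

\begin{fact}\label{fact:2}
The measures $\mu$ and $\mu^+$ agree on all continuous local $O(N)$-invariant functions.
\end{fact}

\begin{proof}[Proof of Fact~\ref{fact:2}]
Put $\mathcal D(X)=\mu^+(X)-\mu(X)$, and call $J$ \emph{null} if $\mathcal D(W_J)=0$. The modification $J^\beta$ is null, since its weight is $1$. For $\lambda>0$, let $\pi_\lambda$ be the law of $\sqrt\lambda\,|G|$, with $G$ standard Gaussian in $\R^N$. Its support is $[0,\infty)$, and
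\begin{equation}\label{eq:mix}
e^{\lambda|x|^2/2}=\int F(tx)\,\pi_\lambda(dt).
\end{equation}

\emph{Changing existing couplings.} Suppose that $J$ is null and does not use the site $*$. Let $J'$ be obtained by lowering one coupling $J_{uv}$ by $\lambda\in(0,J_{uv}]$. By \eqref{eq:mix},
\[
W_J=e^{-\lambda}\int W_{J'}\,F\big(t(\sigma_u+\sigma_v)\big)\,\pi_\lambda(dt).
\]
The integrand is the weight of a modification, in which $*$ is coupled to $u$ and $v$ with strength $t$. By Fact~\ref{fact:1}, $\mathcal D$ is nonnegative on it. Since the integral has $\mathcal D=0$, so does the integrand for every $t$, by continuity. At $t=0$ this says that $J'$ is null.

Call a set $\mathcal E$ of pairs of lattice sites \emph{good} if it is the support of a null modification. The function $\mathcal D(W_J)$ is entire in any finite set of couplings. So, by repeating the previous step, every modification supported in a good set is null. The edge set of $\Z^d$ is good.

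\emph{Creating new couplings.} Let $\mathcal E$ be the support of a null $J$, and let $v\in\Z^d$. Let $\mathcal N$ be the set of $\mathcal E$-neighbours of $v$, and put $x=\sum_{u\in\mathcal N}\sigma_u$. Let $J_t$ be $J$ with all couplings between $v$ and $\mathcal N$ set to $t$. Each $J_t$ is null.

Integrating out $\sigma_v$ by the Gibbs property, we find $\mathcal D(W_{J_0}F(tx))=\mathcal D(W_{J_t})=0$. Two uses of \eqref{eq:mix} give
\[
0=\mathcal D\big(W_{J_0}e^{|x|^2}\big)=\int\mathcal D\big(W_{J_0}e^{|x|^2/2}F(tx)\big)\,\pi_1(dt)=\int\mathcal D\big(W_{J_t}e^{|x|^2/2}\big)\,\pi_1(dt).
\]
Up to a constant factor, $W_{J_t}e^{|x|^2/2}$ is the weight obtained from $J_t$ by adding $1$ to the coupling of every pair in $\mathcal N$. By Fact~\ref{fact:1} again, these modifications are null. So $\mathcal E$ remains good when all pairs in $\mathcal N$ are added to it.

Since $\Z^d$ is connected, every finite set of pairs is contained in a good set. Differentiating in the couplings, we see that $\mathcal D$ vanishes on all polynomials in the products $\sigma_u\cdot\sigma_v$. These products separate $O(N)$-orbits, and the Stone--Weierstrass theorem finishes the proof.
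\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gibbs}]
We first check that $\mu^+$ is ergodic. By (b) and (c), almost all its ergodic components have magnetization $m^*e_1$. So $\mu^+(\st_0\st_u)$ tends to $0$ in Ces\`aro mean. Lemma~\ref{lem:cov} passes to the limit, and gives the same decay for the covariances of all local polynomials. This is ergodicity.

Let $\mu\in\G_\beta$ be ergodic. By Proposition~\ref{prop:mag}, we can rotate it so that $\mu(\sigma_0)=m^*e_1$. By Fact~\ref{fact:2}, the averages of $\mu$ and $\mu^+$ over $O(N)$ coincide. Both averages are ergodic decompositions, and such a decomposition is unique. Hence $\mu$ is the image of $\mu^+$ under an element of $O(N)$. This element can be taken to be a rotation, since $\mu^+$ is invariant under $\st\mapsto-\st$.

If $m^*=0$, the first paragraph also applies to a limit of $\av{\cdot}_{L,0}$. This limit is then ergodic and $O(N)$-invariant, so the orbit of $\mu^+$ is a single point.

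Finally, the left and right derivatives of $f(\cdot,0)$ at $\beta$ are values of $\sum_{i=1}^d\mu(\sigma_0\cdot\sigma_{u_i})$ with $\mu\in\G_\beta$, where $u_1,\dots,u_d$ is the standard basis of $\Z^d$. We have shown that this quantity does not depend on $\mu$. The convex function $f(\cdot,0)$ is therefore differentiable, and so continuously differentiable.
\end{proof}

\end{document}
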